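\documentclass{amsart}
\usepackage{amsmath, amsthm, amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thmA}{Theorem A}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\R{\mathbb R}
\def\C{\mathbb C}
\def\Q{\mathbb Q}
\def\Z{\mathbb Z}
\def\H{\mathbb H}
\def\D{\mathcal D}
\def\V{\mathcal V}
\def\W{\mathcal W}
\def\SL{\mathrm{SL}}
\def\PSL{\mathrm{PSL}}
\def\PGL{\mathrm{PGL}}
\def\vol{\mathrm{vol}}

\title{Algebraic traces and lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A torsion-free geometrically finite Kleinian group lies in a lattice if and only if it is conjugate into $\PSL(2,\overline{\Q})$. Every non-real number field stable under complex conjugation is the trace field of a cusped hyperbolic $3$-manifold, and every non-real algebraic number is a cusp shape.
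\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the arithmetic that can occur inside a finite volume hyperbolic $3$-manifold $M$. By rigidity, the holonomy of $M$ can be conjugated into $\PSL(2,\overline{\Q})$, and its traces generate a number field. In \cite{Calegari}, Calegari raised the problem of which fields occur when $M$ is noncompact. He proved that the trace field of a once-punctured torus bundle has no real place, and showed that a single totally geodesic surface with rational traces can constrain the field of the whole manifold.

Behind this problem lies a more basic one: which Kleinian groups are subgroups of lattices? Such a group must be defined over $\overline{\Q}$. Brooks \cite{Brooks} showed that a geometrically finite group can be placed in a lattice after an arbitrarily small deformation, but the deformation loses all control of the traces.

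We show that no deformation is needed. Algebraicity is the only obstruction, and the field of definition can be kept, provided it is stable under complex conjugation.

\subsection{Statement of results}

In \S 2 we study patterns of round discs defined over a number field, any two of which are disjoint or orthogonal. Reflecting in such discs removes the ends of a Kleinian group, except for certain polygonal \emph{gaps}. We do not close the gaps. Instead we glue many Kleinian groups together along gaps that match.

In \S 3 we show that every gap can be subdivided into gaps from one finite list. The matching problem becomes a finite system of linear equations, to be solved in non-negative integers.

In \S 4 we solve these equations and obtain the main theorem.

\begin{thmA}
Let $K\subset\C$ be a number field which is stable under complex conjugation and not contained in $\R$. Let $\Delta<\PSL(2,K)$ be a torsion-free geometrically finite Kleinian group of infinite covolume. Then $\Delta$ is contained in a torsion-free lattice $\Gamma<\PGL(2,K)$ such that:
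\begin{enumerate}
\item the invariant trace field of $\Gamma$ is $K$;
\item $\Gamma$ is cocompact if $\Delta$ is convex cocompact;
\item every rank two cusp subgroup of $\Delta$ is a full cusp subgroup of $\Gamma$.
\end{enumerate}
\end{thmA}

In \S 5 we draw consequences. We determine exactly which flat tori are cusp sections, and which hyperbolic surfaces are totally geodesic, in finite volume hyperbolic $3$-manifolds. We also show that every field $K$ as in Theorem A is the trace field of a punctured surface bundle. Thus nothing like Calegari's theorem holds when the fiber is unrestricted.

\subsection{Earlier work}

Cusp shapes were known to be dense in moduli space by work of Nimershiem \cite{Nimershiem}, and totally geodesic surfaces by work of Fujii and Soma \cite{FujiiSoma}. Neumann \cite{Neumann} conjectured that every non-real number field is an invariant trace field. Cusped arithmetic manifolds give the imaginary quadratic fields, and gluing along thrice-punctured spheres gives their composita; see \cite[\S 5.6]{MacReid}. Our method does not reach fields which are moved by complex conjugation.

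The proof borrows several ideas. Closing a Kleinian group by reflections in circles is due to Brooks. Perturbing a free group into a lattice by means of a finite labelled graph is due to Bowen \cite{Bowen}. Keeping planes apart by the integrality of their inner products comes from Agol \cite{Agol}. Solving gluing equations with the help of an invariant measure is in the spirit of Kahn and Markovic \cite{KM}.

\section{Discs, gaps, pieces}

\subsection{Circles over $K$}

Fix $K$ as in Theorem A and put $F=K\cap\R$. Let $S$ be a finite set of places of $K$, stable under conjugation, which contains the archimedean places and the two primes over some prime of $F$ that splits in $K$. Let $\mathcal O$ be the ring of $S$-integers and put $\Gamma_0=\SL(2,\mathcal O)$. When $\Gamma_0$ acts on $\H^3$ or $S^2$ we ignore its center.

Let $V$ be the $F$-vector space of Hermitian $2\times2$ matrices over $K$, with quadratic form $q=-\det$ and $\langle v,v\rangle=q(v)$. A vector $v$ with $q(v)>0$ determines a circle in $S^2$, also written $v$, and a plane $P_v\subset\H^3$. Reflection in $v$ has coefficients in $K$. Two circles meet if and only if $\langle v,w\rangle^2\le q(v)q(w)$, and are orthogonal if and only if $\langle v,w\rangle=0$. The circle $v$ is \emph{anisotropic} if it contains no point of $\mathbb P^1(K)$. Equivalently, $q(v)$ is not a norm from $K$; equivalently, $q$ is anisotropic on $v^\perp$.

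By strong approximation \cite[Theorem 7.12]{PR}, $\Gamma_0$ is dense in $\SL(2,\C)$, and remains so under congruence conditions at finitely many primes outside $S$. Likewise the stabilizer of $v$ in $\Gamma_0$ is dense in its stabilizer $\mathrm{SU}(1,1)$ in $\SL(2,\C)$.

Fix one anisotropic circle and call its $\Gamma_0$-translates \emph{standard}. A circle is \emph{admissible} if it is anisotropic and is either standard or orthogonal to a standard circle. Standard circles are dense among all circles. If $v$ is admissible and not standard, they are also dense among the circles orthogonal to $v$.

\subsection{Patterns}

A \emph{pattern} is a set of closed round discs with admissible boundaries, such that two discs which meet have orthogonal boundaries, exactly one of which is standard. The \emph{graph} of a pattern has the discs as vertices and the orthogonal pairs as edges. It is planar and bipartite.

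A \emph{cycle} $c$ is a finite pattern whose graph is an oriented circuit. Its complement has two components, and the one on the left is its \emph{gap}. We write $\bar c$ for the reversed cycle. The \emph{label} of a cycle, or of its gap, is its $\Gamma_0$-orbit. A gap of a pattern $\D$ is the gap of a cycle in $\D$ which meets no disc of $\D$. A \emph{tile} is a finite pattern all of whose complementary components are gaps.

If $c$ bounds a gap of $\D$ and $\bar c$ bounds a gap of a tile $\Pi$, then $\D\cup\Pi$ is a pattern. This is because two discs orthogonal to a third are disjoint when they cut disjoint arcs from its boundary. We say that the gap of $c$ has been \emph{subdivided}.

\subsection{Chains}

Let $\W$ be a $\Gamma_0$-invariant set of admissible circles containing the standard ones. Call $\W$ \emph{flexible} if it has the following property. Let $\D$ be a finite pattern, and let $\alpha$ be a smooth embedded arc which meets the discs only at its endpoints, one lying just in the disc $v$ and the other just in the disc $w$. Then every neighborhood of $\alpha$ contains discs $u_1,\dots,u_k$, with $k\ge3$ and boundaries in $\W$, whose addition gives a pattern in which the only new edges are those of the path $v,u_1,\dots,u_k,w$. We call this path a \emph{chain} along $\alpha$.

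\begin{lemma}\label{chains}
The set of all admissible circles is flexible.
\end{lemma}
\begin{proof}
Ignoring arithmetic, there is such a chain of small discs, as long as we like and with $k$ of either parity. Choose the parity so that standard and non-standard discs can alternate. First perturb the discs which are to be standard. One which is next to $v$ or $w$ can be kept orthogonal to it, and the others are unconstrained.

We may arrange that consecutive standard discs $x,x'$ span an anisotropic plane in $V$. Indeed, put $a=q(x)=q(x')$. Modulo a large prime, $\Gamma_0$ is transitive on vectors of norm $a$. So a congruence condition on whichever of $x,x'$ is unconstrained and chosen later makes $\langle x,x'\rangle^2-a^2$ a non-square. We use different primes for different pairs.

The circles orthogonal to both $x$ and $x'$ form a positive definite binary space, similar to the norm form of a quadratic extension $L/F$. Comparing discriminants gives $L\ne K$. Choose a large prime of $F$ which is split in $L$ and inert in $K$. By weak approximation, the binary space contains vectors $z$, close to any given real direction, for which $q(z)$ has odd valuation at this prime. Such a circle is anisotropic and not standard. These circles complete the chain.
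\end{proof}

\begin{lemma}\label{spokes}
If $\W$ is flexible, any complementary component of a nonempty finite pattern can be cut into gaps by adding finitely many discs with boundaries in $\W$, all close to that component.
\end{lemma}
\begin{proof}
Add chains until the component is simply connected. Put a small standard disc inside it, and join this disc to each boundary arc by two chains, all disjoint from each other.
\end{proof}

\subsection{Pieces}

A pattern $\D$ determines a convex polyhedron $P(\D)\subset\H^3$, obtained by deleting the open half-spaces over its discs. It has a face for each disc, a right-angled edge for each orthogonal pair, and no vertices. Let $\hat P(\D)$ be the union of $P(\D)$ with the closures of the gaps.

\begin{definition}
A \emph{piece} is a pair $A=(\Delta,\D)$, where $\Delta<\Gamma_0$ is discrete and torsion-free and preserves the pattern $\D$. We require that $\hat P(\D)$ be a manifold with corners on which $\Delta$ acts properly, and that the quotient be compact after deleting neighborhoods of finitely many rank two cusps. The piece is \emph{free} if $\Delta$ is a free group. The \emph{gaps of $A$} are the $\Delta$-orbits of gaps of $\D$.
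\end{definition}

Tiles are free pieces with $\Delta$ trivial. Subdividing the gaps of a piece equivariantly gives a piece. By Poincar\'e's theorem, $\Delta$ and the reflections in $\D$ generate a discrete group $\Delta_A$. It is the fundamental group of the aspherical orbifold obtained from $\hat P(\D)/\Delta$ by making each face a mirror.

\begin{lemma}\label{cutting}
Let $(\Delta,\D)$ be a piece without cusps. Consider finitely many $\Delta$-orbits of disjoint compact discs, properly embedded in $P(\D)$, each with boundary running once around the faces of a cycle. Let $Z$ be a component of $\hat P(\D)$ cut along these discs. Then the stabilizer of $Z$ and the discs of $\D$ whose faces meet $Z$ form a piece. Its gaps are the gaps in $Z$ together with, for each cutting disc on $Z$, the gap of its cycle on the side away from $Z$.
\end{lemma}
\begin{proof}
A cutting disc with cycle $c$ divides $\hat P(c)$ into two balls, each containing one gap. Attach to $Z$, abstractly, the ball on the side away from $Z$. The finite part of the result is complete, locally convex, and mapped to $\H^3$ by a local isometry. It therefore embeds as a convex set \cite[\S I.1.4]{CEG}, which is the polyhedron determined by its faces.
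\end{proof}

\subsection{Gluing}

\begin{proposition}\label{gluing}
Suppose the gaps of a finite collection of pieces can be divided into pairs with opposite labels. Let $(\Delta,\D)$ be one of the pieces, where $\D$ has at least three gaps. Then $\Delta$ lies in a torsion-free lattice $\Gamma<\PGL(2,K)$. If no piece has a cusp, $\Gamma$ is cocompact. Rank two cusp subgroups of $\Delta$ are full cusp subgroups of $\Gamma$.
\end{proposition}
\begin{proof}
For each pair choose an element of $\Gamma_0$ taking one cycle to the reverse of the other, and glue the orbifolds accordingly. Keep the component containing $(\Delta,\D)$. This is a compact aspherical orbifold whose boundary consists of tori. Its fundamental group $\hat\Gamma$ is that of a graph of groups. The vertex groups are the $\Delta_A$, and the edge groups are the groups $J_c$ generated by the reflections in a cycle $c$. The chosen elements define a homomorphism from $\hat\Gamma$ to the group of M\"obius and anti-M\"obius maps with coefficients in $K$.

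To an oriented edge leaving the vertex $A$ through the gap of $c$, associate the union of the $J_c$-translates of that gap. Extending equivariantly, we get a nonempty open set $B_e\subset S^2$ for each oriented edge $e$ of the Bass--Serre tree. Distinct edges leaving one vertex have disjoint sets, by Poincar\'e's theorem. Moreover $B_e\cup B_{\bar e}$ is dense, because the closures of the two gaps of $c$ form a fundamental domain for $J_c$ on its domain of discontinuity. Hence, along a reduced path $e_1,\dots,e_n$, we have $B_{e_n}\subset\overline{B_{e_1}}$.

Let $p$ be the vertex stabilized by the group of $(\Delta,\D)$, and take three edges $e_1,e_2,e_3$ leaving $p$. Suppose $\gamma\in\hat\Gamma$ acts so nearly as the identity that $\gamma B_{e_i}$ meets $B_{e_i}$ for each $i$. If $\gamma p\neq p$, let $e$ be the first edge from $p$ towards $\gamma p$. At least two of the edges $\gamma e_i$ point away from $p$. For these, $B_{e_i}$ meets $\overline{B_e}$, so $e_i=e$. This is absurd. So $\gamma$ lies in the vertex group, which is discrete. Therefore $\hat\Gamma$ acts faithfully and discretely.

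Map $\hat\Gamma$ to $(\Z/2\Z)^2$ by sending standard reflections to $(1,0)$, other reflections to $(0,1)$, and the groups of the pieces and the gluing elements to zero. The kernel $\Gamma$ contains $\Delta$, preserves orientation, and is torsion-free. It is non-elementary, finitely generated, and has Euler characteristic zero. So its compact core is bounded by tori and it is a lattice. If there are no cusps then $H_3(\Gamma;\Z)\ne0$, so $\Gamma$ is cocompact.

Finally, no $J_c$ contains a parabolic. So a rank two cusp subgroup of $\Delta$ fixes only the vertex $p$, and its centralizer lies in the vertex group. That centralizer preserves a horoball inside $P(\D)$, and so lies in $\Delta$.
\end{proof}

\section{Subdivision of gaps}

\subsection{The other places}

Put $G=\SL(2,\C)$, and let $G'$ be the product of the groups $\SL(2,K_w)$ over the places $w\in S$ other than the given embedding. Then $\Gamma_0$ is a lattice in $G\times G'$. We write $\beta'$ for the image of $\beta\in\Gamma_0$ in $G'$. The group $G'$ acts properly and cocompactly on a product $Y$ of hyperbolic spaces and trees. Fix base points $o\in\H^3$ and $o'\in Y$. We use two parts of reduction theory; see \cite[Chapters 4 and 5]{PR}.

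First, a point of $\H^3\times Y$ determines a norm of covolume one on $K_w^2$ for each $w\in S$. Use the standard norms for $w\notin S$. For $\xi\in\mathbb P^1(K)$ spanned by $e\in K^2$, put
$$b_\xi=-\sum_w\log\|e\|_w,$$
normalized so that the product formula holds. These functions are uniformly Lipschitz and are permuted by $\Gamma_0$. The product formula gives $b_\xi+b_{\xi'}\le0$ for $\xi\ne\xi'$. By Mahler's criterion, a set is relatively compact modulo $\Gamma_0$ if and only if $\sup_\xi b_\xi$ is bounded above on it. Fix one tree factor of $Y$, scaled so that $b_\xi$ decreases at unit speed along rays in that factor which point away from $\xi$.

Second, let $\V$ be a finite union of $\Gamma_0$-orbits of anisotropic circles. For $v\in\V$, let $Y_v$ be a large neighborhood of an orbit in $Y$ of the stabilizer of $\pm v$ in $G'$, chosen equivariantly and so as to be path connected. By Witt's theorem the orthogonal pairs in $\V$ lie in finitely many $G'$-orbits. So we may also assume that $Y_v$ meets $Y_w$ whenever $v\perp w$. Since $v$ is anisotropic, its stabilizer in $\Gamma_0$ acts cocompactly on $P_v\times Y_v$. In particular the sets $P_v\times Y_v$ form a locally finite family, on whose union the $b_\xi$ are uniformly bounded above.

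\subsection{Frames}

\begin{lemma}\label{frames}
Let $Z\subset\H^3$, and let $y:Z\to Y$ be a map whose image on each set $Z_\xi=\{x: b_\xi(x,y(x))>0\}$ has diameter at most $1$. Then to each $x\in Z$ one can assign a nonempty set of elements of $\Gamma_0$, the \emph{frames} at $x$, as follows. For every frame $\gamma$ at $x$:
\begin{enumerate}
\item $d(\gamma o,x)\le R_0$;
\item if $\gamma_1$ is a frame at $x_1$, and $(x_1,y(x_1))$ is within $r$ of $(x,y(x))$, then $\gamma^{-1}\gamma_1$ lies in a finite set;
\item if $v\in\V$ and $(x,y(x))$ is within $r$ of $P_v\times Y_v$, then $\gamma^{-1}v$ lies in a finite set;
\item if $\beta\in\Gamma_0$ and $(x,y(x))$ is within $r$ of $\beta(o,o')$, then $\gamma^{-1}\beta$ lies in a finite set.
\end{enumerate}
The constant $R_0$ and the finite sets are independent of $Z$ and $y$. The finite sets depend on $r$, and in (3) on $\V$.
\end{lemma}
\begin{proof}
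The sets $Z_\xi$ are disjoint. For each nonempty one, choose a point of $y(Z_\xi)$ and a ray $y_\xi(s)$ from it which moves away from $\xi$ in the chosen tree. Put
$$y^*(x)=y_\xi\bigl(b_\xi(x,y(x))\bigr)\quad\text{for }x\in Z_\xi,$$
and $y^*(x)=y(x)$ elsewhere. On $Z_\xi$ the function $|b_\xi(x,y^*(x))|$ is uniformly bounded, and this bounds every other $b_{\xi'}$ from above. So there is a fixed compact set $L$ such that $(x,y^*(x))$ always lies in $\Gamma_0L$. Call $\gamma$ a frame at $x$ if $(x,y^*(x))\in\gamma L$. This gives (1).

In (2), if $x$ and $x_1$ lie in the same $Z_\xi$, then $y^*(x)$ and $y^*(x_1)$ are boundedly close on one ray. Otherwise all the $b_\xi$ are bounded above at both points, so $y^*$ is boundedly close to $y$ at both. In (3) and (4) the $b_\xi$ are again bounded above, so $y^*(x)$ is boundedly close to $y(x)$. Discreteness and local finiteness now give the claims.
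\end{proof}

\subsection{Charts}

Let $C\subset\H^3$ be closed and convex, let $\Omega_C$ be the part of $S^2$ outside its closure, and let $t\ge1$. For $z\in\Omega_C$, consider the ray to $z$ which leaves $C$ orthogonally. Let $p(z)$ be its initial point and $x(z)$ the point at distance $t$ along it. In the upper half-space model with $o$ at height one above $0$, choose $g_z\in G$ taking $o$ to $x(z)$ and $0$ to $z$. Put
$$E_s(z)=g_z\{|\zeta|<s\},\qquad E(z)=E_1(z).$$
Thus $E(z)$ bounds a half-space at distance $t$ from $C$.

If $E(z)$ meets $E(z')$, then $d(x(z),x(z'))=O(1)$ and $d(p(z),p(z'))=O(e^{-t})$, with absolute constants. So there is an absolute $\kappa>0$ such that $z'\in E_{1/2}(z)$ whenever $E_\kappa(z)$ meets $E_\kappa(z')$. A \emph{net} is a set $\{z_i\}$ such that the discs $E_\kappa(z_i)$ are disjoint and the discs $E_{1/2}(z_i)$ cover $\Omega_C$. Each $E(z_i)$ then meets a bounded number of the others.

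Suppose a group $\Delta<\Gamma_0$ preserves $C$, and each of its nontrivial elements moves every $E(z)$ off itself. Then a maximal invariant set with the discs $E_\kappa(z_i)$ disjoint is a $\Delta$-invariant net.

\begin{lemma}\label{mesh}
Fix a flexible set $\W$, a number $R$, a finite set $\mathcal S\subset\Gamma_0$ and a finite set $\mathcal T$ of circles. There are a finite set of labels and a number $m$ with the following property.

Let $C$ and $\Delta$ be as above, with a $\Delta$-invariant net $\{z_i\}$ and a $\Delta$-invariant pattern $\D$. Suppose elements $\gamma_i\in\Gamma_0$ are given equivariantly, so that
\begin{enumerate}
\item[(a)] $d(\gamma_io,x(z_i))\le R$;
\item[(b)] $\gamma_i^{-1}\gamma_j\in\mathcal S$ whenever $E(z_i)$ meets $E(z_j)$;
\item[(c)] $\gamma_i^{-1}v\in\mathcal T$ whenever a circle $v$ of $\D$ meets $E(z_i)$.
\end{enumerate}
Call $i$ \emph{active} if $\D$ does not cover $E_{1/2}(z_i)$. Then one can add discs with boundaries in $\W$ to $\D$, equivariantly and each inside some $E(z_i)$, so that the uncovered part of $\Omega_C$ is a union of gaps with labels in the finite set. Each gap lies in $E(z_i)$ for some active $i$, and each such $E(z_i)$ contains at most $m$ gaps.
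\end{lemma}
\begin{proof}
Color the orbits of the net with a bounded number of colors, so that discs $E(z_i)$ of the same color are disjoint. We treat the colors in turn. The induction hypothesis is that, for active $i$, every disc present which meets $E(z_i)$ is the $\gamma_i$-translate of a disc from a fixed finite list. Initially this is (c).

For an active $i$ of the current color, take a generic circle in the annulus $E(z_i)\setminus \overline{E_{1/2}(z_i)}$, parallel to its boundary. If it misses all the discs, put two small standard discs on it. Replace each uncovered arc by a chain inside the annulus. The union of the discs now separates $E_{1/2}(z_i)$ from the outside of $E(z_i)$.

After translating by $\gamma_i^{-1}$, the data for this step are a subset of the finite list and the element $\gamma_i^{-1}g_{z_i}$. By (a), this element lies in a compact set. A choice of chains which works for one element works for all nearby ones, so finitely many choices suffice. By (b), the induction hypothesis persists with a larger finite list.

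At the end, each uncovered component lies in some active $E(z_i)$. There it is the $\gamma_i$-translate of one of finitely many regions. Cut these into gaps by Lemma~\ref{spokes}, again using finitely many choices.
\end{proof}

\subsection{Finitely many labels}

\begin{proposition}\label{reduce}
Let $\W$ be flexible, and let $\V$ be a finite union of orbits of admissible circles. There is a finite set of labels such that every finite pattern with circles in $\V$ extends to a tile whose gaps have labels in this set. The new discs have boundaries in $\W$. The new discs and the gaps can be made arbitrarily small.
\end{proposition}
\begin{proof}
There is a continuous map $y:S^2\to Y$ which sends each circle $v$ of the pattern into $Y_v$. To build it, send each crossing point of $v$ and $w$ into $Y_v\cap Y_w$, extend over the arcs by connectedness, and extend over the sphere by contractibility of $Y$.

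Take $C=\{o\}$ and $t$ large, and regard $y$ as a map on the sphere $Z$ of radius $t$ about $o$. The functions $b_\xi$ are uniformly bounded above on the compact set $\{o\}\times y(S^2)$. Hence each $Z_\xi$ has visual diameter $O(e^{-t/2})$, and Lemma~\ref{frames} applies when $t$ is large.

Choose a net, and a frame $\gamma_i$ at each $x(z_i)$. For large $t$, the values $y(z_i)$ and $y(z_j)$ are within $1$ when $E(z_i)$ meets $E(z_j)$. Also, if a circle $v$ of the pattern meets $E(z_i)$, then $P_v$ passes within an absolute distance of $x(z_i)$, and $y(z_i)$ is within $1$ of $Y_v$. So the hypotheses of Lemma~\ref{mesh} hold, with $R$, $\mathcal S$ and $\mathcal T$ depending only on $\V$.
\end{proof}

The new discs may lie outside $\V$. A second application removes this defect.

\begin{corollary}\label{closed}
There are a flexible set $\V$, consisting of finitely many orbits, and a finite set $\Lambda$ of labels of cycles with circles in $\V$, closed under reversal, with the following property. Every finite pattern with circles in $\V$ extends to a tile with labels in $\Lambda$.
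\end{corollary}
\begin{proof}
Apply Proposition~\ref{reduce} to patterns of standard circles, allowing all admissible circles as new ones. Let $\V$ be the set of circles which occur in the resulting labels. It is a finite union of orbits.

To see that $\V$ is flexible, let $\alpha$ be an arc to be replaced by a chain. Put a small standard disc in the middle of $\alpha$. At each end which lies on a non-standard disc, put a small standard disc orthogonal to that disc. We are reduced to an arc between two disjoint standard discs. Extend the pattern consisting of these two discs to a tile with circles in $\V$, whose new discs and gaps are very small. The discs which meet the arc, or bound a gap meeting it, form a connected graph. A shortest path in this graph between the two ends is the required chain.

Now apply Proposition~\ref{reduce} with $\W=\V$, and add the reversed labels.
\end{proof}

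From now on, all patterns have their circles in this set $\V$. Every gap can be subdivided into gaps with labels in $\Lambda$.

\section{Lattices}

Let $\mathbb E$ be the real vector space generated by $\Lambda$, subject to the relations $\bar\lambda=-\lambda$. It is finite dimensional; fix a norm on it. If the gaps of a piece $A$ have labels in $\Lambda$, let $\partial A\in\mathbb E$ be the sum of these labels.

\subsection{Thick Schottky groups}

Call a Kleinian group \emph{$\theta$-fat} if, seen from any point of its convex hull, its limit set contains three points at pairwise visual distance at least $\theta$.

\begin{lemma}\label{thick}
For some $\theta>0$ there are $\theta$-fat, convex cocompact, nonabelian free groups $H$ for which $\vol(\mathrm{core}\,H)/|\chi(H)|$ is arbitrarily large.
\end{lemma}
\begin{proof}
Let $\pi$ be the fiber group of a closed hyperbolic surface bundle. Cut the fiber along a nonseparating curve. Let $H^1<\pi$ be the group of the cut surface and $\tau$ the stable letter. The group
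$$H^N=\langle \tau^jH^1\tau^{-j}: 0\le j<N\rangle$$
is free, with Euler characteristic $N\chi(\pi)$. It has infinite index in $\pi$, so it is convex cocompact \cite{ScottSwarup}.

Let $\pi'$ be the group generated by all the $\tau^jH^1\tau^{-j}$. It is normal in $\pi$, so its limit set is $S^2$. Take a compact set $A$ which embeds in $\H^3/\pi$; its volume can be as large as we like. For some $k$, it lies in the hull of the group generated by the conjugates with $|j|\le k$. The sets $\tau^jA$ with $k\le j<N-k$ then lie in the hull of $H^N$, and embed disjointly in the quotient. So the core of $H^N$ has volume at least $(N-2k)\vol(A)$.

The points $h\tau^jo$, with $h\in H^N$ and $0\le j<N$, are the vertices of a connected graph with edges of bounded length, which accumulates on the whole limit set. From each vertex one sees three uniformly separated limit points, coming from a conjugate of $H^1$. Suppose $\theta$-fatness fails at a point $p$ of the hull. Then, seen from $p$, the limit set lies in two nearly antipodal discs of radius $\theta$, and meets both. The graph crosses the plane through $p$ midway between these discs. From a vertex near that plane, both discs have visual diameter $O(\theta)$. For small $\theta$, independent of $N$, this is a contradiction.
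\end{proof}

\subsection{Reversing a tile}

The next proposition is the heart of the argument. We place copies of a tile throughout a thick Schottky group and then cut them out. The number of copies grows with the volume of the core, while the number of other gaps grows only with the Euler characteristic.

\begin{proposition}\label{reverse}
Let $\Pi$ be a tile with labels in $\Lambda$, and let $\epsilon>0$. There are finitely many free pieces $A_i$ with labels in $\Lambda$, and an integer $N\ge1$, such that
$$\Bigl\|\sum_i\partial A_i+N\,\partial\Pi\Bigr\|\le\epsilon N.$$
\end{proposition}
\begin{proof}
In this proof a constant or finite set is \emph{uniform} if it may depend on $\Pi$, but not on the group $H$ chosen in Step 3.

\smallskip
\emph{Step 1: copies of $\Pi$.}
Choose $o_\Pi$ in the interior of $P(\Pi)$. Choose $R_1$ so large that the sphere of radius $R_1$ about $o_\Pi$ meets $P(\Pi)$ in disjoint discs, one cutting off each gap. Let $U$ be a small compact neighborhood of the identity in $G'$. Given $g'\in G'$, call $\beta\in\Gamma_0$ a \emph{copy} if $\beta'\in g'U$. Its \emph{center} is $\beta o_\Pi$, and the planes of $\beta\Pi$ are \emph{walls}. If $U$ is small enough, then:
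\begin{enumerate}
\item[(i)] two distinct walls whose closures meet are orthogonal, and exactly one is standard;
\item[(ii)] the only walls within $R_1+1$ of the center of a copy $\beta$ are those of $\beta\Pi$, and distinct copies have centers more than $2R_1+2$ apart.
\end{enumerate}

To see this, represent the circles of $\Pi$ by vectors with entries in $\mathcal O$. Let $v,w$ be two of them, and let $\beta=\beta_1^{-1}\beta_2$ for copies $\beta_1,\beta_2$. The number $2\langle v,\beta w\rangle$ is an $S$-integer. At every place of $S$ except the given one, it is close to $2\langle v,w\rangle$. If the circles $v$ and $\beta w$ meet, it is also bounded at the given place. By discreteness, $\langle v,\beta w\rangle=\langle v,w\rangle$.

If $v\ne w$, it follows that $v$ meets $w$, so both inner products vanish. If $v=w$, then $\beta v-v$ is a null vector in $v^\perp$, so it is zero by anisotropy. This proves (i). Similarly, if $\beta P_w$ passes within $R_1+1$ of $o_\Pi$, the integral vector $\beta w$ is bounded at the given place and close to $w$ at the others, so it equals $w$. The last assertion of (ii) follows from the discreteness of $\Gamma_0$ in $G\times G'$.

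\smallskip
\emph{Step 2: decorations.}
Apply Lemma~\ref{frames} with $Z=\H^3$ and $y$ constantly equal to $g'o'$. For the rays in its proof, use $g'$-translates of two fixed rays which leave $o'$ by different edges, preferring the first whenever it points away from $\xi$. The frames, copies and walls are the \emph{objects} of the \emph{decoration} of $g'$. The \emph{support} of a frame $\gamma$ is $\gamma o$, that of a copy is its center, and that of a wall is the wall itself. The decoration depends measurably and $\Gamma_0$-equivariantly on $g'$. By Lemma~\ref{frames}:
\begin{enumerate}
\item[(iii)] every point is within $R_0$ of the support of a frame;
\item[(iv)] if an object has support within $r$ of that of a frame $\gamma$, its translate by $\gamma^{-1}$ lies in a uniform finite set depending on $r$.
\end{enumerate}

\smallskip
\emph{Step 3: a periodic decoration.}
Take $H$ as in Lemma~\ref{thick}, lifted to $G$, with free basis $h_1,\dots,h_k$. Let $A$ be a compact subset of its hull, disjoint from its translates, with at least half the volume of the core. The group $H$ acts on the right of $X=\Gamma_0\backslash(G\times G')$ and preserves the Haar probability measure. We use a large radius $\rho$ and a small number $\eta$, both depending on $H$.

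For $g=(g_\infty,g')$, choose a frame $\gamma(g)$ of the decoration of $g'$ with support within $R_0$ of $g_\infty o$. Do this measurably and equivariantly. The element $u(g)=\gamma(g)^{-1}g_\infty$ lies in a compact set, which we divide into finitely many Borel sets of diameter less than $\eta$. The \emph{type} of $g$ records:
\begin{itemize}
\item the Borel set containing $u(g)$;
\item the elements $\kappa_i(g)=\gamma(g)^{-1}\gamma(gh_i)$;
\item the translates by $\gamma(g)^{-1}$ of the objects whose supports meet $B(\gamma(g)o,\rho)$;
\item the number $m(g)$ of copies with center in $g_\infty A$.
\end{itemize}
By (iv) there are finitely many types, and the type is a function on $X$. Unfolding the integral gives $\int_X m=\delta\,\vol(A)$, where $\delta>0$ is uniform.

Let $w_i(s,s')$ be the measure of the set of $g$ of type $s$ for which $gh_i$ has type $s'$. Both marginals of $w_i$ equal the distribution of types. These are linear equations with integer coefficients, so they have a nearby rational solution with the same support. Clearing denominators, we obtain a finite right $H$-set whose points are given types, with two properties. Each pair $(j,jh_i)$ has the types of some pair $(g,gh_i)$, and the mean of $m$ is at least $\delta\,\vol(A)/2$. Passing to an orbit, we may take this set to be $H_1\backslash H$, where $H_1$ has finite index $n$. Write $s(h)$ for the type of $H_1h$.

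Define $\gamma_h\in\Gamma_0$ by $\gamma_1=1$ and $\gamma_{hh_i}=\gamma_h\kappa_i(s(h))$. Then $a\mapsto\gamma_a$ is a homomorphism on $H_1$, with image $\Delta'$ say, and $\gamma_{ah}=\gamma_a\gamma_h$ for $a\in H_1$. Choose a representative of each type $s$, let $u(s)$ be its value of $u$, and put $g_h=\gamma_hu(s(h))$. Then $g_h^{-1}g_{hh_i}$ tends to $h_i$ as $\eta\to0$, uniformly in $h$.

By the local-to-global principle for quasigeodesics, if $\eta$ is small then $h\mapsto g_ho$ is a quasi-isometric embedding, with constants depending only on $H$. Moreover, the translate of its limit set by $g_h^{-1}$ tends to the limit set of $H$ as $\eta\to0$, uniformly in $h$. So for small $\eta$, the group $\Delta'\cong H_1$ is convex cocompact and $\theta/2$-fat. Let $C$ be its hull. For small $\eta$, the sets $g_hA$ are disjoint and lie within distance $1$ of $C$.

Let $O_h$ be the $\gamma_h$-translate of the set of objects recorded in $s(h)$. Fix $\rho_0$, depending on $H$, so that every ball of uniformly bounded radius used below, centered at uniformly bounded distance from $C$, lies in some $B(\gamma_ho,\rho_0)$. The \emph{periodic decoration} consists of the objects of $O_h$ whose supports meet $B(\gamma_ho,\rho_0)$, for all $h\in H$. It is $\Delta'$-invariant.

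We claim that if $\rho$ is large, any object of the periodic decoration whose support meets $B(\gamma_{h'}o,\rho_0)$ belongs to $O_{h'}$. Suppose the object comes from $O_h$. Its support is convex, so by stability of quasigeodesics it meets $B(\gamma_jo,\rho)$ for every $j$ on the path from $h$ to $h'$ in the Cayley tree. For adjacent vertices $j,j'$, the sets $O_j$ and $O_{j'}$ are restrictions of a single decoration. So the object passes from each $O_j$ to the next, which proves the claim. The required $\rho$ is independent of $\eta$.

Thus on each of the balls in question, the periodic decoration agrees with a genuine one, and (i)--(iv) hold there. Let $N$ be the number of $\Delta'$-orbits of its copies with center within $1$ of $C$. Counting those with center in the sets $g_hA$ gives
\begin{equation}\label{many}
N\ge \tfrac14\,\delta\, n\,\vol(\mathrm{core}\,H).
\end{equation}

\smallskip
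\emph{Step 4: capping off.}
Put $r=R_1+3$, and keep only the walls which meet the $r$-neighborhood $C_r$ of $C$. If the closures of two of them meet, then by thinness of triangles both pass uniformly close to one point of $C_r$. So (i) holds for all remaining walls.

An element of $\Delta'$ which moves a point of $C$ at most $1$ moves a frame to a nearby frame. By (iv) it is conjugate into a uniform finite set. So translation lengths in $\Delta'$ have a uniform positive lower bound. Hence there is a uniform $t>r+1$ for which each disc $E(z)$ associated to $C$ is disjoint from its translates. Choose a $\Delta'$-invariant net $\{z_i\}$.

By fatness, and comparison with a thrice-punctured sphere, the Poincar\'e metric of $\Omega_C$ is at least a uniform multiple of the visual metric from $p(z_i)$. So each $E_\kappa(z_i)$ has Poincar\'e area uniformly bounded below. Since $\Omega_C/\Delta'$ has area $4\pi n|\chi(H)|$, the net has $O(n|\chi(H)|)$ orbits.

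Choose frames $\gamma_i$ of the periodic decoration within $R_0$ of the points $x(z_i)$, equivariantly. A wall which meets $C_r$, and whose circle meets $E(z_i)$, passes within an absolute distance of $x(z_i)$. So by (iv), conditions (a)--(c) of Lemma~\ref{mesh} hold for the walls, with uniform data.

In particular the walls are locally finite in $\H^3\cup\Omega_C$. They cut this space into finitely many $\Delta'$-orbits of chambers, and the stabilizer of each closed chamber acts cocompactly on it. By (i), the discs behind the faces of a chamber form a pattern. Apply Lemma~\ref{mesh} to this pattern and the stabilizer of the chamber, with $\W=\V$. The result is a free piece, and the half-spaces over the new discs miss $C_r$.

Each $i$ is active for a uniformly bounded number of chambers. So, with one chamber from each orbit, we obtain free pieces having $O(n|\chi(H)|)$ gaps in total. Their labels lie in a uniform finite set.

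\smallskip
\emph{Step 5: removing the copies.}
Let $\beta$ be a copy with center within $1$ of $C$. By (ii), in the ball of radius $R_1+1$ about its center, the capped chamber containing that center agrees with $\beta P(\Pi)$. Cut along the discs in which the sphere of radius $R_1$ meets the chamber, and discard the inside. Do this for all such copies.

By Lemma~\ref{cutting}, what remains is a finite collection of free pieces. Each of the $N$ orbits of copies contributes one gap opposite to each gap of $\Pi$. Subdivide the gaps from Step 4 into gaps with labels in $\Lambda$, using a fixed subdivision for each label. The resulting pieces satisfy
$$\Bigl\|\sum_i\partial A_i+N\,\partial\Pi\Bigr\|=O(n|\chi(H)|),$$
with a uniform constant. By (\ref{many}) and Lemma~\ref{thick}, a suitable choice of $H$ makes this at most $\epsilon N$.
\end{proof}

\subsection{Homology}

Call a real function $f$ on the set of all labels \emph{additive} if its sum over the gaps of every tile is zero. In particular $f(\bar c)=-f(c)$. For a piece $A$, write $f(A)$ for the sum of $f$ over its gaps.

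Let $f$ be additive. Then for each pattern, $f$ extends uniquely to a linear function on the cycle space of its graph. Uniqueness holds because induced circuits span the cycle space. For existence we may assume that the pattern is finite, and hence, by Corollary~\ref{closed}, that it is a tile. The cycle space of a tile is generated by its gaps, subject only to the relation that their sum is zero. So the values of $f$ on the gaps define a linear function. This function has the right value on every cycle $c$, since $c$ and the discs on its left form a tile.

This has the following consequence. Let $\Xi$ be a finite simplicial complex with a homomorphism $\pi_1(\Xi)\to\Gamma_0/\{\pm1\}$. Suppose that we equivariantly assign a disc to each vertex of the universal cover, and to each edge a walk through successively orthogonal discs joining the discs at its ends. Suppose the discs used on any one simplex form a pattern. Then evaluating $f$ on the boundaries of triangles defines a simplicial $2$-cocycle on $\Xi$.

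\begin{lemma}\label{handlebody}
If $f$ is additive and $A=(\Delta,\D)$ is a free piece, then $f(A)=0$.
\end{lemma}
\begin{proof}
The manifold $\Xi=\hat P(\D)/\Delta$ is irreducible with free fundamental group, so it is a handlebody. Hence $\partial\hat P(\D)$ is connected, and so is the graph of $\D$.

Triangulate $\Xi$ so that the $1$-skeleton of its boundary misses the gaps and is transverse to the edges of the polyhedron. Assign to each boundary vertex the face containing it, and to each boundary edge the sequence of faces which it crosses. Extend over the interior vertices and edges, using connectedness of the graph. The resulting cocycle takes the value $f(A)$ on $\partial\Xi$, which is null-homologous.
\end{proof}

For a general Kleinian group the graph will be disconnected, and we have to let chains cross.

\begin{lemma}\label{start}
Let $\Delta<\PSL(2,K)$ be torsion-free and geometrically finite, of infinite covolume and with no rank one cusps. If $S$ is large enough, there is a piece $A=(\Delta,\D)$ such that $\D$ has at least three gaps and $f(A)=0$ for every additive $f$.
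\end{lemma}
\begin{proof}
Let $\Omega$ be the domain of discontinuity. Truncating the cusps of $(\H^3\cup\Omega)/\Delta$ gives a compact manifold bounded by $\Sigma=\Omega/\Delta$ and some tori. For each torus $T$, there is an element of $\PSL(2,K)$ which conjugates each translation in $\pi_1(T)$ to its fourth power. Attach along $T$ the mapping torus of the corresponding self-cover, which has degree $16$. We obtain a finite complex $\Xi$, with a homomorphism $\pi_1(\Xi)\to\PSL(2,K)$ extending the holonomy. Each $T$ is rationally null-homologous in $\Xi$, and therefore so is $\Sigma$. Choose $S$ so that the image of this homomorphism has entries in $\mathcal O$.

Triangulate $\Xi$ so that $\Sigma$ is a full subcomplex whose triangles lift to embedded triangles in $\Omega$. Extend the developing map of $\Sigma$ to an equivariant map from the $1$-skeleton of the universal cover of $\Xi$ to $S^2$. Take it to be smooth and injective on edges, and in general position on each simplex. Two edges of a common simplex then cross at finitely many points, and we may assume that all such points on a given edge are distinct.

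Put small standard discs around the images of the vertices and around these crossing points, equivariantly. Replace the remaining arcs by thin chains, again equivariantly. There are finitely many orbits of simplices. So if the discs are small enough, those on any one simplex form a pattern, in which crossing edges share a disc.

The discs along the edges of $\Sigma$ form a $\Delta$-invariant pattern $\D$ in $\Omega$, with one gap for each triangle, and $A=(\Delta,\D)$ is a piece. The cocycle determined by $f$ takes the value $f(A)$ on $\Sigma$, so $f(A)=0$.
\end{proof}

\subsection{The main theorem}

\begin{thmA}
Let $K\subset\C$ be a number field which is stable under complex conjugation and not contained in $\R$. Let $\Delta<\PSL(2,K)$ be a torsion-free geometrically finite Kleinian group of infinite covolume. Then $\Delta$ is contained in a torsion-free lattice $\Gamma<\PGL(2,K)$ such that:
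\begin{enumerate}
\item the invariant trace field of $\Gamma$ is $K$;
\item $\Gamma$ is cocompact if $\Delta$ is convex cocompact;
\item every rank two cusp subgroup of $\Delta$ is a full cusp subgroup of $\Gamma$.
\end{enumerate}
\end{thmA}
\begin{proof}
We first enlarge $\Delta$ using the Klein--Maskit combination theorems \cite[Chapter VII]{Maskit}. Choose $\mu\in K$ of very large modulus such that $(\mu+\mu^{-1})^2$ generates $K$. Adjoin, as a free factor, an element with eigenvalues $\mu^{\pm1}$ whose fixed points are $K$-rational points in a small disc of the domain of discontinuity. Then, at each rank one cusp, adjoin a sufficiently long transverse translation defined over $K$. The new group is torsion-free, geometrically finite and of infinite covolume, and it has no rank one cusps. It is convex cocompact if $\Delta$ is, and the old rank two cusp subgroups remain maximal. We may therefore replace $\Delta$ by this group. Any lattice in $\PGL(2,K)$ containing it satisfies (1).

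Choose $S$ and a piece $A_0=(\Delta,\D)$ as in Lemma~\ref{start}. Subdivide its gaps so that their labels lie in $\Lambda$; this does not change the value of an additive function. Let $\mathcal C\subset\mathbb E$ be the convex cone generated by the vectors $\partial A$, where $A$ runs over the free pieces with labels in $\Lambda$.

Let $f$ be a linear function on $\mathbb E$ which is non-negative on $\mathcal C$. If $\Pi$ is a tile with labels in $\Lambda$, then $f(\partial\Pi)\ge0$. Proposition~\ref{reverse} gives $f(\partial\Pi)\le\epsilon\|f\|$ for every $\epsilon>0$. So $f(\partial\Pi)=0$.

Extend $f$ to all labels, by subdividing a gap into gaps with labels in $\Lambda$ and summing. This is well defined, because a subdivision of the gap of $c$ and a subdivision of the gap of $\bar c$ together form a tile with labels in $\Lambda$. Subdividing all the gaps of an arbitrary tile shows that the extension is additive. By Lemmas~\ref{handlebody} and~\ref{start}, $f$ vanishes on $\mathcal C$ and on $\partial A_0$.

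By duality, the closure of $\mathcal C$ is a linear subspace containing $\partial A_0$. A convex set which is dense in a finite dimensional vector space is the whole space. Hence $-\partial A_0\in\mathcal C$. The vectors involved are integral, so there are free pieces $A_i$ and positive integers $n_i$ with
$$n_0\,\partial A_0+\sum_{i\ge1}n_i\,\partial A_i=0.$$
Take $2n_i$ copies of each $A_i$, including $A_0$. The factor $2$ takes care of labels equal to their own reverse. The gaps of this collection can be divided into pairs with opposite labels, and Proposition~\ref{gluing} completes the proof.
\end{proof}

\begin{remark}
Algebraicity is used above all through the lattice $\Gamma_0<G\times G'$. Its discreteness makes the set of labels finite, and its finite covolume supplies the invariant measure in Proposition~\ref{reverse}.
\end{remark}

\begin{remark}
The lattice $\Gamma$ is normalized by reflections, so its invariant trace field must be stable under complex conjugation. Treating other fields would require a substitute for the mirrors. The proof also gives no useful bound on the covolume.
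\end{remark}

\section{Subgroups, cusps, trace fields}

\subsection{Subgroups of lattices}

\begin{corollary}\label{subgroups}
A torsion-free geometrically finite Kleinian group is contained in a lattice if and only if it is conjugate into $\PSL(2,\overline{\Q})$. For a non-elementary group, this is equivalent to all its traces being algebraic.
\end{corollary}
\begin{proof}
Lattices are conjugate into $\PSL(2,\overline{\Q})$, and so are non-elementary groups with algebraic traces; see \cite[Chapter 3]{MacReid}. Conversely, let $K$ be the field generated by $\sqrt{-1}$, the entries of a finite generating set, and their complex conjugates. If the group is not already a lattice, apply Theorem A.
\end{proof}

\begin{corollary}
A complete orientable hyperbolic surface of finite area admits a totally geodesic isometric immersion into a finite volume hyperbolic $3$-manifold if and only if its traces are algebraic. If the surface is closed, the $3$-manifold can be taken to be closed.
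\end{corollary}
\begin{proof}
Apply Corollary~\ref{subgroups} and Theorem A(2) to the Fuchsian group of the surface.
\end{proof}

In particular, every pseudo-rational surface in the sense of \cite{Calegari} occurs in some hyperbolic $3$-manifold. In the same way, taking $\Delta$ cyclic shows that $\ell>0$ is the translation length of an element of some cocompact lattice if and only if $e^\ell$ is algebraic.

\subsection{Cusp shapes}

\begin{corollary}\label{cusps}
The torus $\C/(\Z+\tau\Z)$ is similar to a cusp section of a finite volume hyperbolic $3$-manifold if and only if $\tau$ is algebraic.
\end{corollary}
\begin{proof}
A cusp shape lies in the invariant trace field \cite{NeumannReid}. Conversely, apply Theorem A(3) to the group generated by the translations by $1$ and $\tau$, with $K=\Q(\tau,\bar\tau)$.
\end{proof}

\subsection{Trace fields and real places}

\begin{corollary}
Let $K\subset\C$ be a non-real number field which is stable under complex conjugation. There is a hyperbolic punctured surface bundle over $S^1$ whose trace field and invariant trace field both equal $K$, and which has a cusp whose shape generates $K$.
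\end{corollary}
\begin{proof}
Write $K=\Q(\tau)$, and let $\Gamma$ be the lattice from the proof of Corollary~\ref{cusps}. Every finite index subgroup of the group generated by the squares in $\Gamma$ has trace field $K$; see \cite[\S 3.3]{MacReid}. By Wise's virtual fibering theorem \cite{Wise}, one of these subgroups is the group of a surface bundle. Passing to a finite cover does not change the field generated by a cusp shape.
\end{proof}

Thus every non-real Galois extension of $\Q$, and every CM field, is the trace field of a cusped manifold, and every number field is contained in one. Taking quadratic extensions of totally real fields, we find punctured surface bundles whose trace fields have any prescribed even number of real places and any prescribed positive number of complex places.

\end{document}
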